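# Frege is exponentially weaker than extended Frege in Łukasiewicz logic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an unconditional exponential lower bound on the size of dag-like Frege proofs in infinite-valued Łukasiewicz logic. The hard formulas have polynomial-size extended Frege proofs, so the two systems are exponentially separated. The same formulas give both results for product logic, Abelian logic, Hájek's basic logic BL, monoidal t-norm logic MTL and uninorm logic UL.

## 1. Introduction

### 1.1 Previous results

Two central problems of proof complexity go back to Cook and Reckhow [6]. Do some tautologies require superpolynomial Frege proofs? Is extended Frege, which may abbreviate formulas by new variables, superpolynomially stronger than Frege? Both are open for classical logic.

For some nonclassical logics the first problem has been solved.

- Hrubeš [8] proved exponential lower bounds for intuitionistic logic and several modal logics.
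- Jeřábek [10] extended them to superintuitionistic and transitive modal logics of infinite branching, and separated extended Frege from substitution Frege there. His results for bounded branching are conditional [11].
- Jalali [9] transferred the lower bounds to substructural logics lying below a superintuitionistic logic of infinite branching.
- Akbar Tabatabai and Jalali [4] reached classical linear and affine logic. Akbar Tabatabai [3] separated the extended Frege systems of different substructural logics.

These bounds rest on variants of the feasible disjunction property and on monotone circuit lower bounds. They do not apply to logics with linearly ordered truth values. Nor do they separate Frege from extended Frege for one logic.

To my knowledge, no superpolynomial Frege lower bound was known for Łukasiewicz logic, product logic, Abelian logic or BL. I also know of no previous superpolynomial separation of Frege from extended Frege in a standard propositional logic. We solve both problems for these four logics and many others. Łukasiewicz logic, like classical logic, is coNP-complete [13], so the lower bound does not come from a harder decision problem.

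### 1.2 Definitions

We use the usual language $\{*,\to,\wedge,\vee,\mathbf 0,\mathbf 1\}$. A *chain* is a totally ordered commutative monoid with product $*$ and unit $\mathbf 1$, together with an element $\mathbf 0$ and an operation $\to$ such that
$$a*b\le c\iff a\le b\to c.$$
The operations $\wedge,\vee$ are minimum and maximum. An element is *designated* if it is at least $\mathbf 1$. Thus $a\to b$ is designated exactly when $a\le b$. A rule is *valid* in a chain if every assignment that designates its premises designates its conclusion.

A *Frege system* $F$ is a finite set of schematic rules; axioms are rules without premises. Proofs are dag-like, and their size is the total number of occurrences of variables, constants and connectives. As in [9, 11], $F$ is a Frege system *for* a logic if derivability in $F$ is the consequence relation of that logic. *Extended Frege* also allows axioms $p\leftrightarrow A$, where $p$ is a new variable that occurs neither in $A$ nor in the conclusion.

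We need three chains. Each is a subset of the lexicographically ordered group $\mathbb Z\times\mathbb Z$, with $\mathbf 1=(0,0)$.

- $\mathbf Z$ consists of all pairs $(0,g)$, with $a*b=a+b$, $a\to b=b-a$ and $\mathbf 0=\mathbf 1$.
- Chang's algebra $\mathbf C$ is the interval from $\mathbf 0=(-1,0)$ to $\mathbf 1$, with $a*b=\max(a+b,\mathbf 0)$ and $a\to b=\min(b-a,\mathbf 1)$.
- The product chain $\mathbf P$ consists of the pairs $(0,g)$ with $g\le0$, with the operations of $\mathbf C$, and an absorbing least element $\mathbf 0=(-1,0)$. Here $\mathbf 0\to a=\mathbf 1$, and $a\to\mathbf 0=\mathbf 0$ for $a\ne\mathbf 0$.

Consider two conditions on a Frege system $F$.

**(L)** In one of the chains $\mathbf Z,\mathbf C,\mathbf P$, all rules of $F$ are valid.

**(U)** Every rule that is valid in all chains is derivable in $F$.

### 1.3 Results

**Theorem 1.** There are formulas $\Phi_n$ of size $O(n^{3/2}\log n)$ with the following properties.

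**(a)** If $F$ satisfies (L), every $F$-proof of $\Phi_n$ has size $2^{\Omega(\sqrt n)}$.

**(b)** If $F$ satisfies (U), then $\Phi_n$ has extended Frege proofs over $F$ of size $n^{O(1)}$. It also has $F$-proofs with $n^{O(1)}$ lines and size $2^{O(\sqrt n\log n)}$.

Each logic in the abstract is strongly complete for a class of chains [7, 12], so its Frege systems satisfy (U). They also satisfy (L): $\mathbf Z$ is a model of Abelian logic, $\mathbf P$ of product logic, and $\mathbf C$ of Łukasiewicz logic and all its sublogics. The extra constants $\top,\bot$ of UL are read as $\mathbf 1,\mathbf 0$ in $\mathbf C$.

**Corollary 2.** Frege systems require exponential-size proofs, and are exponentially weaker than extended Frege systems, for Abelian logic, product logic, and every finitely axiomatizable logic between UL and Łukasiewicz logic. This range includes UL, MTL, BL and Łukasiewicz logic.

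Section 6 determines exactly for which extensions of BL these formulas are hard.

### 1.4 Method

To reach weak logics such as MTL and UL, we adapt an idea of Jalali [9]. She takes formulas that are hard in a strong logic and makes them provable in a weak logic, by supplying the missing structural law only where it is needed. Hardness then transfers along a translation into the strong logic.

Here the missing law is cancellation. A "guard" inside $\Phi_n$ supplies the cancellation that the proof needs.

The main step is the lower bound for the strong logics. Their formulas compute continuous piecewise linear functions. We find a point at which the linear pieces of each formula in a short proof are close to one another in a certain sense modulo 1. We then break ties using values in $\mathbb R/\mathbb Z$. The result respects every inference of the proof but falsifies its conclusion.

Restricting a proof and then evaluating it in a locally consistent way goes back to Ajtai [2]. The unique-neighbour argument in Lemma 4 is borrowed from expander codes [15].

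## 2. The formulas

Throughout, $n$ is sufficiently large. Put
$$E=[n]\times\{0,1\},\qquad k=\lceil\sqrt n\log_2 n\rceil,\qquad K=2^k.$$

Fix constants $D\ge4$ and $0<\gamma<1$, and $D$-element sets $N(e)\subseteq[n]$ for $e\in E$, such that
$$\Bigl|\bigcup_{e\in W}N(e)\Bigr|\ge\tfrac78D|W|\qquad\text{whenever }W\subseteq E,\ |W|\le\gamma n.\tag{Exp}$$

This is a standard lossless expander, and random sets with $D=32$ work. Indeed, a fixed $W$ of size $s$ fails only if more than $4s$ of its $32s$ draws repeat an earlier element. This has probability at most $2^{32s}(64s/n)^{4s}$. There are at most $(6n/s)^s$ such sets $W$, so for small $\gamma$ the total failure probability is at most $\sum_{s\ge1}4^{-s}<1$. Using the explicit expanders of [5] instead makes our formulas constructible in polynomial time when $n$ is a power of two.

The variables are
$$x_j,\ v_j\ \ (j\in[n]),\qquad y_{e,i},\ z_i^-,\ z_i^+\ \ (e\in E,\ 0\le i\le k),\qquad q,\ r.$$
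We write $*$ as juxtaposition and call a product of variables a *monomial*. Put
$$x_{N(e)}=\prod_{l\in N(e)}x_l,\qquad v_{N(e)}=\prod_{l\in N(e)}v_l,\qquad M=r\prod_{j\in[n]}x_jv_j.$$

For $e=(j,b)$, the *block* $\mathcal B_e$ is the following set of strict inequalities:
$$y_{e,0}\,x_{N(e)}<z_0^-\,x_j^D,\tag{1}$$
$$y_{e,i+1}<y_{e,i}^2\quad(i<k),\tag{2}$$
$$q\,v_j^D<y_{e,k}\,v_{N(e)}.\tag{3}$$
The *guard* $\mathcal G$ consists of
$$z_0^-<M,\qquad z_{i+1}^-<(z_i^-)^2\quad(i<k),\tag{4}$$
$$M<z_0^+,\qquad (z_i^+)^2<z_{i+1}^+\quad(i<k),\tag{5}$$
$$(z_k^+)^{2D+1}<q\,(z_k^-)^{2D}.\tag{6}$$

For a set $\mathcal X$ of strict inequalities, let $\overline{\mathcal X}$ be the disjunction of the formulas $B\to A$ over all $(A<B)\in\mathcal X$. It says that some inequality in $\mathcal X$ fails. Define
$$\Phi_n=\overline{\mathcal G}\ \vee\ \bigvee_{j\in[n]}\bigl(\overline{\mathcal B_{(j,0)}}\wedge\overline{\mathcal B_{(j,1)}}\bigr),$$
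with long disjunctions associated to the left. Its size is $O(nk)$.

Thus $\Phi_n$ says that one cannot satisfy the guard together with one block for every $j$. To see why this is true over the additive reals, put $X_j=v_j-Kx_j$. The guard and $\mathcal B_{(j,b)}$ imply that $X_j$ is strictly below the average of the $X_l$ with $l\in N(j,b)$. This is impossible when $X_j$ is maximal.

## 3. The upper bound

For each variable $p$ of $\Phi_n$, put $p^{[0]}=p$ and take new variables $p^{[1]},\dots,p^{[k]}$. Let $\Delta$ be the set of formulas
$$p^{[i+1]}\leftrightarrow p^{[i]}*p^{[i]}\qquad(i<k).$$

**Lemma 3.** If $F$ satisfies (U), then $\Phi_n$ has an $F$-derivation from $\Delta$ of size $n^{O(1)}$.

*Proof.* We use a fixed finite set of rules that are valid in all chains:

- modus ponens and the commutative monoid and lattice laws;
- totality, $(A\to B)\vee(B\to A)$;
- transitivity of $\to$ and monotonicity of $*$ and $\vee$, each also with a side disjunct carried along;
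- from $X\vee Z$ and $Y\vee Z$, infer $(X\wedge Y)\vee Z$;
- from $X\vee(A\to(B\vee C))$, infer $X\vee(A\to B)\vee(A\to C)$.

By (U), each has a fixed derivation in $F$, so each use costs size linear in the instance. In particular, we can rearrange products, and rearrange, weaken and contract disjunctions, in polynomial size.

We write $A\le B$ for $A\to B$, and say that we have $A\le B$ *modulo* $X$ if we have derived $X\vee(A\to B)$. By totality, every inequality of $\mathcal X$ is available in non-strict form modulo $\overline{\mathcal X}$.

For a monomial $A$, let $A^{[i]}$ result from replacing each variable $p$ by $p^{[i]}$, and put $\hat A=A^{[k]}$. From $\Delta$ we derive $A^{[i+1]}\leftrightarrow(A^{[i]})^2$. So from $A\le B$ we get $\hat A\le\hat B$ by squaring $k$ times.

*Step 1.* Fix $e=(j,b)$ and work modulo $\overline{\mathcal B_e}$. From (1) we get $\hat y_{e,0}\hat x_{N(e)}\le\hat z_0^-\hat x_j^D$. From (2) we get $y_{e,i}\le y_{e,0}^{[i]}$ by induction on $i$. With (3), these give
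$$q\,v_j^D\,\hat x_{N(e)}\le\hat z_0^-\,\hat x_j^D\,v_{N(e)}.$$
Put
$$U=\prod_{l\in[n]}\hat x_l,\qquad U_j=\prod_{l\ne j}\hat x_l,\qquad w_j=v_jU_j,\qquad w=\bigvee_{l\in[n]}w_l.$$
Multiply the last inequality by $U_j^D\prod_{l\in N(e)}U_l$ and use $w_l\le w$. This gives
$$q\,(w_jU)^D\le\hat z_0^-\,(wU)^D.\tag{7}$$
Formula (7) does not depend on $b$. So we have it modulo $\overline{\mathcal B_{(j,0)}}\wedge\overline{\mathcal B_{(j,1)}}$, and hence modulo $\Phi_n$.

*Step 2.* Starting from $w\le w$, derive $\Phi_n\vee\bigvee_j(w\le w_j)$. Consider the disjunct $w\le w_j$ and work modulo all the others. By (7),
$$q\,(w_jU)^D\le\hat z_0^-\,(w_jU)^D.$$
The monomial
$$T_j=\hat r^2\,\hat x_j\;v_j^{[0]}v_j^{[1]}\cdots v_j^{[k]}\prod_{l\ne j}\hat v_l^2$$
satisfies $w_jUT_j\leftrightarrow\hat M^2$, with a polynomial-size derivation from $\Delta$. Multiplying by $T_j^D$ gives
$$q\,\hat M^{2D}\le\hat z_0^-\,\hat M^{2D}.\tag{8}$$
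Thus the disjunct $w\le w_j$ can be replaced by (8). Doing this for $j=1,\dots,n$ and contracting gives (8) modulo $\Phi_n$.

*Step 3.* Modulo $\Phi_n$, inequalities (4) and (5) give $\hat z_0^-\le\hat M$ and $z_k^-\le\hat M\le z_k^+$. With (8) we obtain $q(z_k^-)^{2D}\le(z_k^+)^{2D+1}$ modulo $\Phi_n$. By (6), this formula is itself a disjunct of $\Phi_n$. ∎

*Proof of Theorem 1(b).* The members of $\Delta$, listed in order of increasing $i$, are extension axioms. So Lemma 3 gives the extended Frege proof.

Alternatively, substitute for $p^{[i]}$ the balanced product of $2^i$ copies of $p$. The members of $\Delta$ become instances of $A\leftrightarrow A$. The number of lines stays polynomial, and the size is at most $Kn^{O(1)}$. ∎

## 4. Linear pieces of small terms

### 4.1 Terms and forms

From now on we use additive notation. A *term* is built from variables and the constant $0$ by the binary operations $+,-,\max,\min$. Let $|t|$ be the number of leaves of $t$.

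A *form* is a homogeneous linear form with integer coefficients in the variables of $\Phi_n$. Let $f[p]$ be the coefficient of $p$ in $f$, and put $|f|=\sum_p|f[p]|$. We identify a monomial with the sum of its factors. A *point* is a real assignment to the variables of $\Phi_n$.

Define the set $L_\alpha(t)$ of *live forms* of $t$ at a point $\alpha$ as follows.

- For a leaf, $L_\alpha(t)=\{t\}$.
- $L_\alpha(s\pm t)=\{f\pm g: f\in L_\alpha(s),\ g\in L_\alpha(t)\}$.
- For $\max(s,t)$ or $\min(s,t)$, take the live forms of the argument that attains the value at $\alpha$. If $s(\alpha)=t(\alpha)$, take $L_\alpha(s)\cup L_\alpha(t)$.

By induction, $L_\alpha(t)$ is nonempty, and each $f\in L_\alpha(t)$ satisfies $f(\alpha)=t(\alpha)$ and $|f|\le|t|$. Strict comparisons between subterms survive small perturbations, so
$$L_\beta(t)\subseteq L_\alpha(t)\quad\text{for all $\beta$ sufficiently close to $\alpha$.}\tag{9}$$

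### 4.2 Points at which the inequalities are tight

For $e=(j,b)$, let $a_e\in\mathbb Z^n$ be the vector defined by
$$a_e\cdot\xi=D\xi_j-\sum_{l\in N(e)}\xi_l.$$
Then $\sum_l|a_{e,l}|\le2D$.

For $R\subseteq E$, let $V_R$ be the linear space of points given by
$$x_j=\xi_j,\qquad v_j=K\xi_j,\qquad r=\pi-(K+1)\sum_j\xi_j,\qquad z_i^\pm=2^i\pi,\qquad q=K\pi,$$
$$y_{e,i}=2^i(\pi+a_e\cdot\xi)\qquad(e\notin R).$$
Its free real parameters are $\xi_1,\dots,\xi_n,\pi$ and the coordinates $y_{e,i}$ with $e\in R$.

On $V_R$ we have $M=\pi$. Direct substitution shows that the two sides of every inequality in $\mathcal G$, and in $\mathcal B_e$ for $e\notin R$, are equal on $V_R$. Also, $R\subseteq R'$ implies $V_R\subseteq V_{R'}$.

A point of $V_R$ is *generic* if its parameters are linearly independent over $\mathbb Q$. Generic points are dense in $V_R$.

Let $\|x\|$ denote the distance from the real number $x$ to the nearest integer. For a form $f$, put
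$$\varphi_e(f)=\frac1K\sum_{i=0}^k2^if[y_{e,i}],\qquad \nu(f)=\max_{e\in E}\|\varphi_e(f)\|.$$
Then $\nu(f-g)$ is a translation-invariant pseudometric on forms. All diameters below refer to it. Put
$$\Lambda=3n(2D+1)^{\log_2(2n)}=n^{O(1)}.$$

**Lemma 4.** Let $\alpha$ be generic in $V_R$, and let $f$ be a form with $f(\alpha)=0$.

**(i)** $\varphi_e(f)=0$ for every $e\in R$.

**(ii)** Let $\delta\ge|f|/K$. If $\|\varphi_e(f)\|>\delta$ for at most $\gamma n$ indices $e$, then $\nu(f)\le\Lambda\delta$.

*Proof.* Write $\varphi_e$ for $\varphi_e(f)$. By genericity, the coefficient of every parameter in $f(\alpha)$ is zero. For the parameters $y_{e,i}$ with $e\in R$, this gives (i). For the parameter $\xi_l$, using (i), it gives
$$f[x_l]+Kf[v_l]-(K+1)f[r]+K\sum_{e\in E}a_{e,l}\varphi_e=0.$$
Divide by $K$ and reduce modulo 1:
$$\Bigl\|\sum_{e\in E}a_{e,l}\varphi_e\Bigr\|\le\frac{|f[r]-f[x_l]|}{K}\le\delta\qquad(l\in[n]).\tag{10}$$

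Let $W\subseteq E$ with $0<|W|\le\gamma n$. Call $l$ *private* to $e\in W$ if $a_{e,l}=-1$ and $a_{e',l}=0$ for all other $e'\in W$. By (Exp), at least $2\cdot\frac78D|W|-D|W|=\frac34D|W|$ indices lie in exactly one set $N(e)$ with $e\in W$. Discard those that are first coordinates of members of $W$. At least $(\frac34D-1)|W|\ge\frac12D|W|$ indices remain, and each is private. So at least half the members of $W$ have a private index. Let $W'$ consist of the other members.

If $l$ is private to $e$, then (10) gives
$$\|\varphi_e\|\le\delta+\sum_{e'\notin W}|a_{e',l}|\,\|\varphi_{e'}\|.$$
Put $\Sigma(W)=n\delta+\sum_{e\notin W}\|\varphi_e\|$. Distinct members of $W$ have distinct private indices. Summing over $e\in W\setminus W'$ therefore gives
$$\sum_{e\in W\setminus W'}\|\varphi_e\|\le2D\,\Sigma(W),\qquad\text{and so}\qquad\Sigma(W')\le(2D+1)\Sigma(W).$$

Start with $W=\{e:\|\varphi_e\|>\delta\}$, for which $\Sigma(W)\le3n\delta$. After at most $\log_2(2n)$ steps $W\mapsto W'$, the set is empty. Hence $\nu(f)\le\Sigma(\emptyset)\le\Lambda\delta$. ∎

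### 4.3 The restriction lemma

Call $R\subseteq E$ *admissible* if, for each $j$, it contains at most one of $(j,0)$ and $(j,1)$. The next lemma is where we use that terms are trees and not circuits.

**Lemma 5.** There is a constant $\varepsilon>0$ such that the following holds for large $n$, with $S=2^{\varepsilon\sqrt n}$. Let $\mathcal T$ be a set of at most $S$ terms, each with at most $S$ leaves. Then there are an admissible $R$ and a point $\alpha\in V_R$, with all coordinates negative, such that
$$\operatorname{diam}L_\alpha(t)\le K^{-1/2}$$
for every subterm $t$ of a member of $\mathcal T$.

*Proof.* There are at most $2S^2$ subterms. Put $\eta_m=(4\Lambda)^m/K$. For $m=0,\dots,\lfloor\log_2S\rfloor$ we construct increasing admissible sets $R_m$ and generic points $\alpha_m\in V_{R_m}$, with negative coordinates, such that
$$\operatorname{diam}L_{\alpha_m}(t)\le|t|\eta_m\quad\text{for all subterms $t$ with }|t|<2^{m+1}.\tag{11}$$

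Take $R_0=\emptyset$. Choose a generic $\alpha_0$ with all $\xi_j<0$ and $\pi$ sufficiently negative. Then all its coordinates are negative. Condition (11) concerns only leaves, so it holds.

Now suppose that stage $m$ is complete.

*Clusters.* We claim that if $|t|<2^{m+2}$, then $L_{\alpha_m}(t)$ is a union of at most $|t|$ nonempty sets, each of diameter at most $|t|\eta_m$. We call these sets *clusters*.

The proof is by induction on $t$, and leaves are trivial. Otherwise let $t_1,t_2$ be the two arguments of $t$, named so that $|t_2|\le|t_1|$. Then $|t_2|<2^{m+1}$, so by (11) the set $L_{\alpha_m}(t_2)$ is a single cluster. For a sum or difference, combine it with each cluster of $t_1$. This gives at most $|t_1|$ sets of diameter at most $(|t_1|+|t_2|)\eta_m$. For a maximum or minimum, at most $|t_1|+1$ of the existing clusters suffice. This proves the claim.

Choose a representative of each cluster. For each subterm $t$ with $|t|<2^{m+2}$, and each pair $g,g'$ of its representatives, put
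$$W(t,g,g')=\{e\in E:\|\varphi_e(g-g')\|>2|t|\eta_m\}.$$
Call this set *large* if it has more than $\gamma n$ elements. There are at most $2S^4$ large sets.

*Hitting the large sets.* We extend $R_m$ greedily to an admissible $R_{m+1}$ that meets every large set. As long as the current set has at most $\gamma n/2$ elements, every large set not yet met contains at least $\gamma n/2$ elements that can be added admissibly. Since $|E|=2n$, one such element lies in at least a fraction $\gamma/4$ of the large sets not yet met. Add it and repeat.

After $O(\log S)$ additions all large sets are met. Over all stages we add $O(\log^2S)=O(\varepsilon^2n)$ elements, where the implied constant depends only on $\gamma$. For small $\varepsilon$ this is at most $\gamma n/2$, as the greedy step required.

*Perturbation.* We have $\alpha_m\in V_{R_{m+1}}$. Choose a generic $\alpha_{m+1}\in V_{R_{m+1}}$ so close to $\alpha_m$ that its coordinates are negative and (9) applies to all subterms.

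Let $|t|<2^{m+2}$ and $f,f'\in L_{\alpha_{m+1}}(t)$. By (9), both forms lie in $L_{\alpha_m}(t)$. Let $g,g'$ be the representatives of clusters containing them. Then
$$\nu\bigl((f-f')-(g-g')\bigr)\le2|t|\eta_m.\tag{12}$$
The form $f-f'$ vanishes at $\alpha_{m+1}$. By Lemma 4(i), $\varphi_e(f-f')=0$ for all $e\in R_{m+1}$. By (12), the set $W(t,g,g')$ is disjoint from $R_{m+1}$, so it is not large.

The form $g-g'$ vanishes at $\alpha_m$, and $|g-g'|/K\le2|t|\eta_m$. Lemma 4(ii) gives $\nu(g-g')\le2\Lambda|t|\eta_m$. By (12) again,
$$\nu(f-f')\le(2\Lambda+2)|t|\eta_m\le|t|\eta_{m+1}.$$
This completes stage $m+1$.

At the last stage, (11) covers all subterms and bounds their diameters by
$$S(4\Lambda)^{\log_2S}/K=(8\Lambda)^{\varepsilon\sqrt n}/K.$$
Since $\Lambda=n^{O(1)}$ and $K\ge n^{\sqrt n}$, this is at most $K^{-1/2}$ for small $\varepsilon$. ∎

### 4.4 A solution modulo 1

The inequalities (1)–(6) have no real solution. They do have one if values may wrap around the circle $\mathbb R/\mathbb Z$. Let $\langle x\rangle\in[-\frac12,\frac12)$ denote the representative of $x$ modulo 1.

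**Lemma 6.** There is a point $\theta$ with the following properties.

**(i)** For every inequality $A<B$ in (1)–(6), we have $\langle(A-B)(\theta)\rangle<0$.

**(ii)** For every form $f$, we have $\|f(\theta)\|\le2n\,\nu(f)+(4D+2)|f|/K$.

*Proof.* Put
$$c=\frac{4D+2}{K},\qquad\lambda=\frac{1-c}{2K-1},\qquad\mu=\frac1{2K^2}.$$
For large $n$ we have $0<\mu<\lambda<c<\frac12$. Define $\theta$ by
$$x_j=v_j=r=0,\qquad q=\frac{4D+1}{K},\qquad z_i^\pm=\pm(2^{i+1}-1)\mu,\qquad y_{e,i}=-(2^{i+1}-1)\lambda.$$
The values of $(B-A)(\theta)$ are:

| Inequality | (1) | (2) | (3) | (4), (5) | (6) |
|---|---|---|---|---|---|
| Value | $\lambda-\mu$ | $\lambda$ | $1/K-1$ | $\mu$ | $(4D+1)\mu$ |

Each is congruent modulo 1 to a number in $(0,\frac12)$. This proves (i).

For (ii), the identity $2K\lambda=1-c+\lambda$ gives
$$\theta(y_{e,i})+\frac{2^i}{K}=\lambda+\frac{2^i}{K}(c-\lambda)\in[0,c].$$
All other coordinates of $\theta$ have absolute value at most $c$. Hence $|f(\theta)+\sum_e\varphi_e(f)|\le c|f|$, and (ii) follows. ∎

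## 5. Proof of the lower bound

Let all rules of $F$ be valid in $\mathbf A\in\{\mathbf Z,\mathbf C,\mathbf P\}$. Suppose that $\Phi_n$ has an $F$-proof of size at most $S/2$, with $S$ as in Lemma 5. We derive a contradiction for large $n$. By substituting $q$ for any other variables, we may assume that the proof uses only variables of $\Phi_n$.

### 5.1 Translating formulas into terms

Call $\kappa$ the *sort* of a pair $(\kappa,g)$. Whether a pair belongs to $\mathbf A$, and whether it is designated, depend only on its sort and the sign of $g$.

For each connective $\circ$, the sort of $(\kappa,g)\circ(\kappa',h)$ is determined by $\kappa$ and $\kappa'$. For fixed sorts, the second coordinate is given by a term containing each of $g,h,0$ at most once. In $\mathbf C$ the operations are:

| $(\kappa,\kappa')$ | $*$ | $\to$ |
|---|---|---|
| $(0,0)$ | $(0,\ g+h)$ | $(0,\ \min(h-g,0))$ |
| $(0,-1)$ | $(-1,\ \max(g+h,0))$ | $(-1,\ h-g)$ |
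| $(-1,0)$ | $(-1,\ \max(g+h,0))$ | $(0,0)$ |
| $(-1,-1)$ | $(-1,0)$ | $(0,\ \min(h-g,0))$ |

In $\mathbf P$ the first row is the same and all other entries are constants. In $\mathbf Z$ the terms are $g+h$ and $h-g$. In all three chains, $\wedge$ and $\vee$ act as $\min$ and $\max$ on equal sorts, and as projections on unequal sorts.

Once its variables are given sorts, a formula $B$ therefore has a sort $\kappa(B)$ and a term $\tau(B)$ that together compute its value in $\mathbf A$. The number of leaves of $\tau(B)$ is at most the size of $B$. The translation commutes with substitution: if the variables of $B$ receive the sorts of $A_1,\dots,A_p$, then
$$\kappa(B(\bar A))=\kappa(B),\qquad\tau(B(\bar A))=\tau(B)\bigl(\tau(A_1),\dots,\tau(A_p)\bigr).$$

Give all variables of $\Phi_n$ sort $0$. Call a term *relevant* if it is $\tau(A)$ for a subformula $A$ of the proof. Apply Lemma 5 to
$$\mathcal T=\{\max(t,0):t\text{ relevant}\},$$
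obtaining $R$ and $\alpha$. Let $\theta$ be the point from Lemma 6. For every subterm $t$ of a member of $\mathcal T$, and all $f,f'\in L_\alpha(t)$,
$$\|(f-f')(\theta)\|\le\delta_n:=2nK^{-1/2}+(4D+2)\frac{2S}{K}.\tag{13}$$
Note that $\delta_n\to0$.

### 5.2 A locally consistent sign function

For a form $f$, define
$$\sigma(f)=\begin{cases}\operatorname{sgn}f(\alpha)&\text{if }f(\alpha)\ne0,\\ \operatorname{sgn}\langle f(\theta)\rangle&\text{if }f(\alpha)=0.\end{cases}$$

Select one live form $\ell(t)\in L_\alpha(t)$ for each term $t$. A leaf selects itself, and $\ell(s\pm t)=\ell(s)\pm\ell(t)$. If $\sigma(\ell(s)-\ell(t))\ge0$, then $\max(s,t)$ selects $\ell(s)$ and $\min(s,t)$ selects $\ell(t)$. Otherwise the selections are reversed. Put $\sigma(t)=\sigma(\ell(t))$.

**Lemma 7.** Fix terms $\rho_1,\dots,\rho_d$ in variables $u_1,\dots,u_p$. The following holds for all $n$ larger than a bound depending only on this list. If $\bar t=(t_1,\dots,t_p)$ are terms such that every $\rho_i(\bar t)$ is relevant, then there is $\bar g\in\mathbb Z^p$ with
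$$\operatorname{sgn}\rho_i(\bar g)=\sigma(\rho_i(\bar t))\qquad(i=1,\dots,d).$$

*Proof.* Put $f_i=\ell(t_i)$. For each subterm $\rho$ of one of the terms $\max(\rho_i,0)$, follow the selections made in $\rho(\bar t)$. This gives an integer linear form $c_\rho$ in $\bar u$ with $|c_\rho|\le|\rho|$ and $\ell(\rho(\bar t))=c_\rho(\bar f)$.

For each such subterm of the shape $\max(\rho,\rho')$ or $\min(\rho,\rho')$, call $c_\rho-c_{\rho'}$ a *test*. In particular, each $c_{\rho_i}$ is a test. It suffices to find $\bar g\in\mathbb Z^p$ with
$$\operatorname{sgn}c(\bar g)=\sigma(c(\bar f))\quad\text{for every test }c.\tag{14}$$
Indeed, (14) makes every selection correct at $\bar g$. By induction $\rho(\bar g)=c_\rho(\bar g)$ for each subterm $\rho$, and the lemma follows.

Call a test $c$ *tied* if $c(\bar f)$ vanishes at $\alpha$. In that case $c(\bar f)$ is the difference of two live forms of the corresponding maximum or minimum. By (13), the number $b_c=\langle c(\bar f)(\theta)\rangle$ satisfies $|b_c|\le\delta_n$.

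For the fixed list $\rho_1,\dots,\rho_d$, there are only finitely many possible sets of tied tests. So there is a constant $H$ such that the linear relations among the tied tests are always spanned by integer relations $\sum_cm_cc=0$ with $\sum_c|m_c|\le H$. For each such relation, $\sum_cm_cb_c$ is an integer of absolute value at most $H\delta_n$. For large $n$ it is therefore zero. Hence there is $\beta\in\mathbb R^p$ with $c(\beta)=b_c$ for all tied tests $c$.

For small $\zeta>0$, the real vector $\bar f(\alpha)+\zeta\beta$ satisfies (14). Now (14) is a system of homogeneous linear equations and strict inequalities with integer coefficients. Having a real solution, it has a rational one, and hence an integer one. ∎

We apply Lemma 7 only to lists arising from a connective or a rule of $F$, together with a choice of sorts. There are finitely many such lists, so one bound on $n$ suffices for all of them.

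### 5.3 The contradiction

For a subformula $A$ of the proof, put
$$[A]=\bigl(\kappa(A),\ \sigma(\tau(A))\bigr).$$

**Claim 1.** $[A]\in\mathbf A$.

For variables this holds because the coordinates of $\alpha$ are negative. For constants it is immediate. Let $A=A_1\circ A_2$, and let $o(u_1,u_2)$ be the term for $\circ$ at the sorts of $A_1,A_2$. Apply Lemma 7 to the list $u_1,u_2,o$, with $t_i=\tau(A_i)$, obtaining $g_1,g_2$. By induction $[A_i]\in\mathbf A$, so $(\kappa(A_i),g_i)\in\mathbf A$. Applying $\circ$ to these two elements gives an element of $\mathbf A$ with the same sort and sign as $[A]$. Hence $[A]\in\mathbf A$.

**Claim 2.** $[A]$ is designated for every line $A$ of the proof.

We use induction on the lines. Suppose that a line is obtained from a rule $B_1,\dots,B_d\,/\,B_0$ by substituting $A_1,\dots,A_p$ for its variables. Give those variables the sorts $\kappa(A_i)$. Apply Lemma 7 to the list
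$$u_1,\dots,u_p,\ \tau(B_0),\dots,\tau(B_d),$$
with $t_i=\tau(A_i)$, obtaining $\bar g$. By Claim 1, the pairs $(\kappa(A_i),g_i)$ form an assignment in $\mathbf A$. Under it, each $B_j$ has the same sort and sign as $[B_j(\bar A)]$. The premises are designated by the induction hypothesis. The rule is valid in $\mathbf A$, so the conclusion is designated too.

**Claim 3.** $[\Phi_n]$ is not designated.

All subformulas of $\Phi_n$ have sort $0$. Call such a subformula $X$ *negative* if $\sigma(\tau(X))=-1$.

Let $A<B$ belong to $\mathcal G$, or to $\mathcal B_e$ with $e\notin R$. Since $\alpha\in V_R$, the form $A-B$ vanishes at $\alpha$. By Lemma 6(i), $\sigma(A-B)=-1$. The term $\tau(B\to A)$ is either $\tau(A)-\tau(B)$ or $\min(\tau(A)-\tau(B),0)$. In both cases it selects the form $A-B$, so $B\to A$ is negative.

Apply Lemma 7 to the lists $u_1,u_2,\max(u_1,u_2)$ and $u_1,u_2,\min(u_1,u_2)$. It shows that, within $\Phi_n$, a disjunction of negative formulas is negative, and so is a conjunction with a negative conjunct. Hence $\overline{\mathcal G}$ is negative, and so is $\overline{\mathcal B_e}$ for each $e\notin R$. Since $R$ is admissible, every conjunction $\overline{\mathcal B_{(j,0)}}\wedge\overline{\mathcal B_{(j,1)}}$ is negative. Therefore $[\Phi_n]=(0,-1)$, which is not designated.

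Claims 2 and 3 contradict each other. So for large $n$, every $F$-proof of $\Phi_n$ has size greater than $2^{\varepsilon\sqrt n-1}$. This proves Theorem 1(a). ∎

## 6. Further consequences

### 6.1 A dichotomy for extensions of BL

**Corollary 8.** Let $L$ be an extension of BL by finitely many axioms. If $L$ proves $p^m\to p^{m+1}$ for some $m\ge1$, then $\Phi_n$ has polynomial-size Frege proofs in $L$. Otherwise it requires Frege proofs of size $2^{\Omega(\sqrt n)}$, and extended Frege for $L$ is exponentially stronger than Frege.

*Proof.* In the first case, substitute $p^{2^{\min(i,m)}}$ for $p^{[i]}$ in Lemma 3. Every member of $\Delta$ becomes a theorem of $L$ with a constant-size proof.

In the second case, chain completeness gives, for each $m$, an $L$-chain with an element $a$ such that $a^{m+1}<a^m$. An ultraproduct gives an $L$-chain with an element $a$ whose powers are all distinct.

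Every BL-chain is an ordinal sum of totally ordered Wajsberg hoops, the first of which is an MV-chain [1]. In such a hoop, $xy=xz$ implies $y=z$ unless $xy$ is the least element. For $i\le j$ we have $a^i(a^i\to a^j)=a^j=a^ia^{j-i}$, so $a^i\to a^j=a^{j-i}$.

If $a$ lies outside the first summand, its powers together with $\mathbf 0$ form a subalgebra isomorphic to $\mathbf P$. If $a$ lies in the first summand, its powers and their negations form a subalgebra isomorphic to $\mathbf C$. In either case (L) holds, and Theorem 1 applies. ∎

### 6.2 The choice of connectives

**Corollary 9.** Łukasiewicz's original calculus, with connectives $\to,\neg$ and modus ponens, has theorems of size $O(n^{3/2}\log n)$ that have proofs with $n^{O(1)}$ lines but require proofs of size $2^{\Omega(\sqrt n)}$.

*Proof.* Translate $\Phi_n$ to $\Phi_n'$ using
$$A*B:=\neg(A\to\neg B),\qquad A\vee B:=(A\to B)\to B,\qquad A\wedge B:=\neg(\neg A\vee\neg B).$$
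Only right arguments of $\vee$ and $\wedge$ are duplicated. Each symbol of $\Phi_n$ lies in at most four such arguments, so the size grows by a constant factor. The translation of each rule of a Frege system for Łukasiewicz logic has a fixed derivation in the calculus. Translating the proof from Theorem 1(b) therefore gives the bound on lines.

For the lower bound, read $\neg A$ as $A\to\mathbf 0$. By induction on subformulas, $\Phi_n'\leftrightarrow\Phi_n$ has a polynomial-size Frege proof in Łukasiewicz logic. So a proof of $\Phi_n'$ gives a proof of $\Phi_n$ with polynomial overhead, and Theorem 1(a) applies. ∎

In classical logic, adding definable connectives shortens Frege proofs at most polynomially, by Reckhow's theorem [14]. This fails in Łukasiewicz logic.

**Corollary 10.** Adding one definable unary connective to a Frege system for Łukasiewicz logic gives an exponential speed-up on formulas of the original language.

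*Proof.* Add a connective $\operatorname{sq}$ with the axiom $\operatorname{sq}p\leftrightarrow p*p$. Substituting $\operatorname{sq}^ip$ for $p^{[i]}$ in Lemma 3 gives polynomial-size proofs of $\Phi_n$. Without this connective, Theorem 1(a) applies. ∎

Our lower bound is thus a theorem about the standard connectives. It leaves open lower bounds for extended Frege in these logics, and it gives no lower bound for classical Frege.
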